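\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{teo}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\ve}{\varepsilon}
\newcommand{\cS}{\mathcal S}
\newcommand{\one}{\mathbf 1}

\title[Universality of the blow-up for a point nonlinearity]{The NLS equation in dimension one with a supercritical point nonlinearity: universality of the blow-up}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all the singularities of the Schr\"odinger equation with a focusing point nonlinearity
$$
i\partial_t\psi=-\psi''+\alpha\,\delta_0|\psi|^{2\mu}\psi,\qquad \alpha<0,
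$$
in the whole mass-supercritical range $\mu>1$. Every $H^1$-solution which blows up at a finite time $T$ converges, at a power rate and up to a constant phase, to one explicit self-similar solution. No assumption is made on the size, symmetry or decay of the data. This gives the exact blow-up rate, the singularity at time $T$, the growth of the critical norm, and the stability of every blow-up solution. We also prove a universal a priori bound, by which every global solution is bounded in $H^1$. Boundedness of global solutions and universality of rate and profile extend to $N$ concentration points. For $\mu=1$ we show that the self-similar rate never occurs.
\end{abstract}

\maketitle

\section{Introduction and results}

A wave travelling in a linear medium which contains a very thin nonlinear layer is described by a Schr\"odinger equation with a nonlinearity supported at a point,
\begin{equation}\label{nls}
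i\partial_t\psi=-\psi''+\alpha\,\delta_0\,|\psi|^{2\mu}\psi,\qquad x\in\R .
\end{equation}
The Cauchy problem was solved by Adami and Teta \cite{AT}; see \cite{Ten} for a survey. Cacciapuoti, Finco, Noja and Teta \cite{CFNT} derived \eqref{nls} as the limit $\ve\to0$ of the equations with nonlinearity $\ve^{-1}V(x/\ve)|\psi|^{2\mu}\psi$. In the focusing case their theorem requires $\mu<1$, although the regular problems are globally well posed for $\mu<2$, and they ask for a better understanding of this loss. What is lost is global existence: for $\mu\ge1$ solutions of \eqref{nls} can blow up. Our purpose is to describe this blow-up completely when $\mu>1$.

Multiplying $\psi$ by a constant, we take $\alpha=-2$. We write
$$
F(u)=|u|^{2\mu}u,\qquad q(t)=\psi(t,0),\qquad p=2\mu+2,\qquad \sigma=\frac1{4\mu},\qquad \nu=p\sigma=\frac12+2\sigma .
$$
Let $U(t)$ be the free Schr\"odinger group. A \emph{solution} is a function $\psi\in C(I;H^1(\R))$, defined on its maximal interval $I=(T_-,T_+)$, such that
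\begin{equation}\label{duh}
\psi(t,x)=\big(U(t-t_1)\psi(t_1)\big)(x)+\frac{e^{i\pi/4}}{\sqrt\pi}\int_{t_1}^t\frac{e^{ix^2/4(t-t')}}{\sqrt{t-t'}}\,F(q(t'))\,dt'
\end{equation}
for $t_1<t$ in $I$. We use the following facts from \cite{AT} and \cite[Section 1]{HL1}. Each datum in $H^1$ generates a unique solution, which depends continuously on it on compact subintervals of $I$. The $L^2$-norm $\|\psi(t)\|$ and the energy
\begin{equation}\label{energy}
E=\|\psi'(t)\|^2-\frac{2}{\mu+1}|q(t)|^{p}
\end{equation}
are conserved, and $\|\psi'(t)\|\to\infty$ at a finite endpoint of $I$.

For $\mu>1$, Holmer and Liu \cite{HL1} found the sharp condition for blow-up below the ground state, and the lower bound $\|\psi'(t)\|^2\gtrsim(T_+-t)^{-\nu}$. Criteria for scattering and further criteria for blow-up are in \cite{AFH,Ar}. In \cite{HL2} Holmer and Liu constructed, for every $\mu>1$, an exactly self-similar solution of infinite mass. To our knowledge, no $H^1$-solution was known to follow it, and the blow-up rate was not known for any $H^1$-solution.

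The corresponding question for the usual mass-supercritical NLS is a classical one \cite{SS}. Self-similar collapse is expected to be generic there. An open set of data blowing up at the self-similar rate was obtained for slightly supercritical powers in \cite{MRS1}. Exact profiles were constructed in \cite{BMR,DS,DF}, and their stability up to finite codimension is studied in \cite{Li}. These results concern solutions near a given profile, and other regimes, such as collapsing rings, do occur \cite{MRS2}. For \eqref{nls} we can treat all data and all supercritical powers.

We first recall the solution of \cite{HL2} in our notation. There is exactly one $\kappa\in\R$ such that
\begin{equation}\label{zA}
z=\sigma+i\kappa\qquad\text{satisfies}\qquad A^{2\mu}:=e^{-i\pi/4}\,\frac{\Gamma(z+\frac12)}{\Gamma(z)}>0 ,
\end{equation}
and $\kappa>0$ (see Lemma \ref{gamma}). With $A>0$, and with $\mathsf U$ denoting Tricomi's confluent hypergeometric function, we set for $t<0$
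\begin{equation}\label{Psi}
\Psi(t,x)=|t|^{-z}\,Q\Big(\frac{x}{\sqrt{|t|}}\Big),\qquad
Q(y)=\frac{A\,\Gamma(z+\frac12)}{\sqrt\pi}\;\mathsf U\Big(z,\frac12,-\frac{iy^2}{4}\Big).
\end{equation}
Then $Q(0)=A$ and, as $|y|\to\infty$,
\begin{equation}\label{tail}
Q(y)=B|y|^{-2z}\big(1+O(y^{-2})\big),\qquad B=\pi^{-1/2}A\,\Gamma(z+\tfrac12)\,4^z e^{i\pi z/2}.
\end{equation}

Our first result holds for every solution, global or not. We put $E_+=\max(E,0)$ and $\infty^{-\nu}=0$.

\begin{teo}\label{t1}
Let $\mu>1$. There is a constant $c$, depending only on $\mu$, such that every solution satisfies
$$
\|\psi'(t)\|^2+|\psi(t,0)|^p\le c\,\big(E_++(T_+-t)^{-\nu}+(t-T_-)^{-\nu}\big),\qquad t\in(T_-,T_+).
$$
In particular, if $T_+=\infty$ then $\psi(t)$ stays bounded in $H^1$ as $t\to\infty$.
\end{teo}

The second result, which is the main one, says that there is only one way to blow up.

\begin{teo}\label{t2}
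Let $\mu>1$. There are $c>0$ and $\eta\in(0,\sigma)$, depending only on $\mu$, with the following property. Let $\psi$ be any solution with $T:=T_+<\infty$, and put $\tau=T-t$. Then there is $\theta\in\R$ such that
\begin{equation}\label{main}
\big|\psi(t,x)-e^{i\theta}\Psi(t-T,x)\big|\le\frac{c}{(\tau+x^2)^{\sigma}}\Big(\frac{\tau+x^2}{\Lambda}\Big)^{\eta}
\qquad\text{for } 0<\tau\le\frac\Lambda4,\quad x^2\le\Lambda ,
\end{equation}
where $\Lambda\in(0,\infty)$ is any number with $\Lambda\le T_+-T_-$ and $E\le\Lambda^{-\nu}$. Moreover, as $t\to T$:
\begin{itemize}
\item[(i)] $\tau^{z}\psi(t,0)\to Ae^{i\theta}$, $\ \tau^{\nu}\|\psi'(t)\|^2\to\dfrac{2A^p}{\mu+1}$, and $\tau^\nu\|\psi'(t)-e^{i\theta}\Psi'(t-T)\|^2\to0$;
\item[(ii)] $\psi(t)$ converges in $L^2$ to a function $\psi_T$, and $\psi_T(x)=e^{i\theta}B|x|^{-2z}(1+O(|x|^{2\eta}))$ as $x\to0$;
\item[(iii)] the scale-invariant norm satisfies $\int_\R|\psi(t,x)|^{2\mu}dx=|B|^{2\mu}|\log\tau|+O(1)$.
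\end{itemize}
Finally, the set of data $\psi(0)\in H^1$ for which $T_+<\infty$ is open, and $T_+$ and $e^{i\theta}$ are continuous on it.
\end{teo}

As in \cite{AT,CFNT}, one can also take distinct points $y_1,\dots,y_N$ and strengths $\alpha_k\ne0$ of either sign:
\begin{equation}\label{nlsN}
i\partial_t\psi=-\psi''+\sum_{k=1}^N\alpha_k\,\delta_{y_k}|\psi|^{2\mu}\psi .
\end{equation}
The local theory is the same \cite{AT}, with energy $\|\psi'\|^2+\sum_k\frac{\alpha_k}{\mu+1}|\psi(y_k)|^p$. Put $a_k=(2/|\alpha_k|)^{1/(2\mu)}$.

\begin{teo}\label{t3}
Let $\mu>1$, and let $\psi$ be an $H^1$-solution of \eqref{nlsN} with maximal forward interval $[0,T)$. If $T=\infty$, then $\psi$ is bounded in $H^1$. If $T<\infty$, there are a nonempty set $\Sigma\subset\{k:\alpha_k<0\}$ and real functions $\theta_k(t)$ such that, as $\tau=T-t\to0$,
$$
e^{-i\theta_k(t)}\,\tau^\sigma\psi(t,y_k+\sqrt\tau\,y)\longrightarrow\begin{cases}a_kQ(y),&k\in\Sigma,\\ 0,&k\notin\Sigma,\end{cases}
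$$
locally uniformly in $y$, and $\tau^\nu\|\psi'(t)\|^2\to\frac{2A^p}{\mu+1}\sum_{k\in\Sigma}a_k^2$.
\end{teo}

The condition $\mu>1$ is sharp. At the critical power every blow-up solution, whatever its mass, violates the self-similar bound.

\begin{teo}\label{t4}
Let $\mu=1$ and $\alpha=-2$. Every solution of \eqref{nls} with $T=T_+<\infty$ satisfies
$$
\limsup_{t\to T}\frac{(T-t)\,\|\psi'(t)\|^2}{\log|\log(T-t)|}\ \ge\ \frac1{2\pi}.
$$
\end{teo}

The constant $2\pi$ is the one in the log-log law of Merle and Rapha\"el \cite{MR1} for the usual critical NLS. For that equation, self-similar blow-up with arbitrary mass was recently excluded by Kwak and Kwon \cite{KK}.

The proofs rest on one observation. In the variable $s=-\log(T-t)$, the function $w=(T-t)^zq$ solves a convolution equation $w=g+K*F(w)$ with an explicit kernel. Precisely for the choice \eqref{zA} of $z$, one has $\xi\Im\widehat K(\xi)<0$ for all $\xi\neq0$. Hence the equation for $w$ is dissipative, although \eqref{nls} is Hamiltonian and reversible. The way we use this sign condition is Popov's frequency method for Volterra equations \cite{Po,GLS}. It takes the place of the Giga--Kohn monotonicity formula for the heat equation \cite{GK}. Theorem \ref{t1} and the Liouville theorem of Section \ref{s4} are modelled on the parabolic results of \cite{PQS,MZ}. Bounding time averages of the kinetic energy by a localized virial identity is an idea from \cite{MR2,MRS2}.

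Theorem \ref{t1} is proved in Section \ref{s2} and Theorem \ref{t2} in Section \ref{s3}. Section \ref{s4} contains the proofs of Theorems \ref{t3} and \ref{t4}, followed by some remarks.

We write $c$ for positive constants which depend only on $\mu$, and $X\simeq Y$ if $c^{-1}Y\le X\le cY$. The Fourier transform is $\widehat u(\xi)=\int e^{-i\xi s}u(s)\,ds$. Except in the proof of Theorem \ref{t4}, $\mu>1$, so that $0<\sigma<\frac14$ and $\nu<1$.

\section{Self-similar variables: a priori estimates and proof of Theorem \ref{t1}}\label{s2}

The equation is invariant under time translations, under the reversal $\psi\mapsto\overline{\psi(-t,x)}$, and under the scaling
\begin{equation}\label{scal}
\psi\mapsto\lambda^{\sigma}\psi(\lambda t,\sqrt\lambda\,x),\qquad E\mapsto\lambda^\nu E .
\end{equation}

We begin with the function $G(\zeta)=\Gamma(\zeta+\frac12)/\Gamma(\zeta)$ on $\{\Re\zeta\ge0\}\setminus\{0\}$. Let $\arg G$ be the continuous argument which vanishes for $\zeta>0$, and put $\beta=\arg G-\frac\pi4$. Euler's product gives
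$$
\arg G(\zeta)=\sum_{n\ge0}(-1)^n\arg\Big(\zeta+\frac n2\Big),\qquad
\frac{G'}{G}(\zeta)=\sum_{n\ge0}\frac{1/2}{(\zeta+n)(\zeta+n+\frac12)} .
$$
Hence $\arg G$ is odd in $\Im\zeta$ and lies in $[0,\frac\pi2]$ when $\Im\zeta\ge0$. Stirling's formula $G(\zeta)=\zeta^{1/2}(1-\frac1{8\zeta}+O(\zeta^{-2}))$ gives
\begin{equation}\label{stir}
|G(\sigma\pm iy)|\sim y^{1/2},\qquad\beta(\sigma+iy)=\frac{1-4\sigma}{8y}+O(y^{-2})\qquad(y\to+\infty).
\end{equation}
By the reflection formula, $1/G(\frac14+iy)$ is a positive multiple of $\cosh\pi y-i\sinh\pi y$. Therefore
\begin{equation}\label{quarter}
\beta(\tfrac14+iy)=-\arctan e^{-2\pi y},\qquad y\in\R .
\end{equation}

Existence and uniqueness of the root in the next lemma go back to \cite{HL2}. We give a short proof, because we also need its simplicity.

\begin{lem}\label{gamma}
The function $y\mapsto\beta(\sigma+iy)$ has exactly one real zero $\kappa$. This zero is positive and simple, and $\beta(\sigma+iy)$ has the sign of $y-\kappa$.
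\end{lem}

\begin{proof}
Consider the harmonic function $H=\partial_y\beta+4\beta=\Re(G'/G)+4\beta$ in the half-strip $0<\Re\zeta<\frac14$, $y=\Im\zeta>0$. It is bounded below, because $G'/G-1/\zeta$ is bounded there. We check its sign on the three sides.

On the right side, \eqref{quarter} gives $H=\pi\sin(2|\beta|)-4|\beta|>0$, since $0<|\beta|<\frac\pi4$. On the segment $(0,\frac14]$ we have $H=G'/G-\pi\ge0$, since $G'/G$ decreases and equals $\pi$ at $\frac14$.

For the left side, note that by \eqref{quarter} the bounded harmonic function $-\beta$ is positive in the half-plane $\Re\zeta>\frac14$. The Poisson formula then gives $|\partial_y\beta|\le-\beta/(\Re\zeta-\frac14)$, which is $|\partial_y\beta|\le-4\beta$ on $\Re\zeta=\frac12$. Since $G(\zeta)G(\zeta+\frac12)=\zeta$, we have $\beta(iy)=-\beta(\frac12+iy)$ for $y>0$. Thus $H(iy)\ge0$.

By the minimum principle, with the two exceptional boundary points $0$ and $\infty$, we get $H>0$ in the half-strip. So $e^{4y}\beta(\sigma+iy)$ has a positive derivative for $y>0$. It is positive for large $y$ by \eqref{stir}, while $\beta\le-\frac\pi4$ for $y\le0$.
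\end{proof}

We define
$$
K(s)=\frac{e^{i\pi/4}}{\sqrt\pi}\,\frac{e^{-zs}}{\sqrt{1-e^{-s}}}\,\one_{s>0},\qquad\text{so that}\qquad
\widehat K(\xi)=\frac{e^{i\pi/4}}{G(z+i\xi)}=\frac{e^{-i\beta(z+i\xi)}}{|G(z+i\xi)|}
$$
by Euler's Beta integral. In particular $\widehat K(0)=A^{-2\mu}$ and $|\widehat K(\xi)|\simeq(1+|\xi|)^{-1/2}$. By Lemma \ref{gamma} and \eqref{stir}, and because $\beta(z+i\xi)\to-\frac\pi2$ as $\xi\to-\infty$,
\begin{equation}\label{d}
d(\xi):=-\xi\Im\widehat K(\xi)\simeq\begin{cases}\xi^2(1+|\xi|)^{-3/2},&\xi\le0,\\ \xi^2(1+|\xi|)^{-5/2},&\xi\ge0 .\end{cases}
\end{equation}
We shall use the nonnegative quadratic form and the translation invariant norm
$$
D(u)=\frac1{2\pi}\int d(\xi)\,|\widehat u(\xi)|^2d\xi,\qquad
\|g\|_*^2=\frac1{2\pi}\int\frac{\xi^2}{d(\xi)}\,|\widehat g(\xi)|^2d\xi .
$$

Next we prove two estimates on $q$. The $L^2$-norm of $k\mapsto(e^{-itk^2}-1)/k$ is a multiple of $|t|^{1/4}$. Hence, whenever $\phi'\in L^2$,
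\begin{equation}\label{free}
\|U(t)\phi-\phi\|_{\infty}\le c\,|t|^{1/4}\|\phi'\| .
\end{equation}

\begin{lem}\label{hold}
There is $c_0\in(0,1)$ such that the following holds. If $t_1\in I$, $L>0$, $|q(t_1)|\le L$ and $E\le L^p$, then every $t$ with $|t-t_1|\le c_0L^{-4\mu}$ belongs to $I$, and
$$
|q(t)-q(t_1)|\le c\,L^{\mu+1}|t-t_1|^{1/4}\le L .
$$
\end{lem}

\begin{proof}
By scaling and reversal we take $L=1$ and $t>t_1$. Then $\|\psi'(t_1)\|^2\le2$. As long as $|q|\le3$, \eqref{duh} and \eqref{free} give $|q(t)-q(t_1)|\le c|t-t_1|^{1/4}+c|t-t_1|^{1/2}$. By the conservation laws, the solution continues as long as $q$ is bounded. A continuity argument concludes the proof.
\end{proof}

\begin{lem}\label{vir}
If $(t_0-2\rho,t_0+2\rho)\subset I$ and $E\le\rho^{-\nu}$, then $\int_{t_0-\rho}^{t_0+\rho}|q|^p\,dt\le c\,\rho^{1-\nu}$.
\end{lem}

\begin{proof}
We may take $t_0=0$ and $\rho=1$. Fix a smooth $\chi:\R\to[0,1]$, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. For $\ve,R\in(0,1]$ put
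$$
\varphi(x)=x^2\chi\big(\ve\log(|x|/R)\big),\qquad M_R(t)=\int\varphi\,|\psi(t)|^2dx .
$$
The local virial identity \cite[Section 2]{HL1} reads
$$
\ddot M_R=4\int\varphi''|\psi'|^2-\int\varphi''''|\psi|^2-8|q|^p .
$$
Here $\varphi''\le2+c\ve$ and $|\varphi''''|\le c\ve x^{-2}\one_{|x|\ge R}$. Hardy's inequality for $\psi-q$ gives
$$
\ddot M_R\le(8+c\ve)\|\psi'\|^2-8|q|^p+c|q|^2/R .
$$
Now $\|\psi'\|^2\le1+\frac2{\mu+1}|q|^p$, and $\frac2{\mu+1}<1$. We fix $\ve=\ve(\mu)$ small, and use Young's inequality $|q|^2/R\le\delta|q|^p+c_\delta R^{-2\nu}$ and the bound $|\psi(x)|\le|q|+|x|^{1/2}\|\psi'\|$. With a fixed $c_1=c_1(\mu)>0$ we obtain
$$
|q|^p\le-c_1\ddot M_R+cR^{-2\nu},\qquad 0\le M_R\le cR^4\big(|q|^p+R^{-2\nu}\big).
$$
Let $r_j=\frac32-2^{-j-1}$ and $P_j=\int_{-r_j}^{r_j}|q|^p$. Multiply the first inequality by a nonnegative cutoff which equals $1$ on $[-r_j,r_j]$, is supported in $[-r_{j+1},r_{j+1}]$ and has second derivative $O(4^j)$. Integrating by parts,
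$$
P_j\le c\,4^jR^4\big(P_{j+1}+R^{-2\nu}\big)+cR^{-2\nu}.
$$
If $R^2$ is a small fixed multiple of $2^{-j}$, this gives $P_j\le\frac14P_{j+1}+c\,2^{j\nu}$. The sequence $P_j$ is bounded, so iteration gives $P_0\le c$.
\end{proof}

Let $\cS$ be the class of solutions with $(-2,0)\subset I$ and $E\le1$. The time $0$ need not be singular. For $\psi\in\cS$ and $s\ge0$ put
$$
w(s)=e^{-zs}q(-e^{-s}),\qquad \omega(s)=\int_0^1|w(s+h)-w(s)|^2\,dh .
$$
Take $x=0$, $t_1=-e^{-s_1}$ and $t=-e^{-s}$ in \eqref{duh}. Since $2\mu\sigma=\frac12$, we obtain for $s\ge s_1\ge0$
\begin{equation}\label{weq}
w=g+K*\big(F(w)\one_{[s_1,\infty)}\big),\qquad g(s)=e^{-zs}\big(U(-e^{-s})\phi\big)(0),\quad\phi=U(-t_1)\psi(t_1).
\end{equation}

\begin{lem}\label{wlem}
There are $a_0>0$ and $s_0\ge0$, depending only on $\mu$, such that for all $\psi\in\cS$ and $s,s'\ge0$:
\begin{itemize}
\item[(a)] $\int_s^{s+1}|w|^p\le c$;
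\item[(b)] if $L\ge1$, $|w(s)|\le L$ and $|s-s'|\le\delta_L$, then $|w(s')-w(s)|\le c_L|s-s'|^{1/4}$, where $\delta_L,c_L>0$ depend only on $L$ and $\mu$;
\item[(c)] if $s\ge s_0$ and $|w(s)|\le a_0$, then $T_+>0$ and $|q(0)|\le2a_0e^{\sigma s}$.
\end{itemize}
\end{lem}

\begin{proof}
For (a), apply Lemma \ref{vir} with $t_0=-2\rho$, for $\rho=e^{-s}/2$ and $\rho=e^{-s}/4$. For (b), apply Lemma \ref{hold} at $t_1=-e^{-s}$, with $Le^{\sigma s}$ in place of $L$. For (c), let $a_0=c_0^\sigma$ and $a_0e^{\sigma s_0}=1$. Apply Lemma \ref{hold} at the same time with $L=a_0e^{\sigma s}\ge1$, for which $c_0L^{-4\mu}=e^{-s}$.
\end{proof}

The following estimate is the central step.

\begin{prop}\label{diss}
Every $\psi\in\cS$ satisfies $\int_1^\infty\omega(s)\,ds\le c$.
\end{prop}

\begin{proof}
By Lemma \ref{wlem}(a) we can choose $s_1\in[0,1]$ with $|w(s_1)|\le c$. By \eqref{energy} and \eqref{free}, the function $\phi$ in \eqref{weq} satisfies
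\begin{equation}\label{phi}
|\phi(0)|+\|\phi'\|\le c .
\end{equation}
Take $\chi\in C_c^\infty(-1,1)$ with $\sum_{j\in\mathbb Z}\chi(\cdot-j)=1$, and put $\widetilde g=\sum_{j\ge0}\chi(\cdot-j)g$. Then $\widetilde g=g$ on $[0,\infty)$. We first show that
\begin{equation}\label{gstar}
\|\widetilde g\|_*\le c .
\end{equation}
The function $e^{zj}g(\cdot+j)$ is obtained from $g$ on replacing $\phi$ by $\phi(e^{-j/2}\,\cdot)$, which again satisfies \eqref{phi}. Since $\sum_j e^{-\sigma j}<\infty$, it is enough to deduce $\|\chi g\|_*\le c$ from \eqref{phi}. We write
\begin{equation}\label{f}
(U(t)\phi)(0)=\phi(0)+\frac1{2\pi}\int(e^{-itk^2}-1)\widehat\phi(k)\,dk .
\end{equation}
By Plancherel's theorem in the variable $k^2$, the function $\int_{|k|>1}e^{-itk^2}\widehat\phi\,dk$ has $H^{3/4}(\R_t)$-norm at most $c\|\phi'\|$. The rest of \eqref{f} is bounded in $C^1$ on bounded intervals. Hence $\|\chi g\|_{H^{3/4}}\le c$, which controls the part $\xi\le0$ of $\|\chi g\|_*$. For $\xi\ge0$ we have
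$$
\Big|\int e^{-i\xi s}\chi(s)e^{-zs}\big(e^{ik^2e^{-s}}-1\big)\,ds\Big|\le c\,\frac{\min(k^2,1)}{(1+\xi)^2}
$$
after two integrations by parts. Indeed, for $|k|\le1$ the amplitude is $O(k^2)$ in $C^2$. For $|k|>1$ we treat the two terms separately; the phase $-\xi s+k^2e^{-s}$ has derivative $-(\xi+k^2e^{-s})$, which dominates $1+\xi$ and all the higher derivatives. Since $\int\min(k^2,1)|\widehat\phi|\,dk\le c\|\phi'\|$, we get $|\widehat{\chi g}(\xi)|\le c(1+\xi)^{-2}$ for $\xi\ge0$. In view of \eqref{d}, this proves \eqref{gstar}.

Now fix $S>2$ and put
$$
u=F(w)\one_{[s_1,S]},\qquad\widetilde w=\widetilde g+K*u ,
$$
so that $\widetilde w=w$ on $[s_1,S]$. Recall that multiplication by the indicator of an interval is bounded on $H^r$ for $0\le r<\frac12$. Since $w$ is locally $C^{1/4}$, we have $u\in H^{1/8}$, and so $\widetilde w\in H^{5/8}$. Then $F(\widetilde w)\in H^{5/8}$, hence $u\in H^{1/4}$ and $\widetilde w\in H^{3/4}$. We claim that
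\begin{equation}\label{chain}
\frac1{2\pi}\Re\int\overline{\widehat u}\;i\xi\,\widehat{\widetilde w}\,d\xi=\frac{|w(S)|^p-|w(s_1)|^p}{p}.
\end{equation}
For smooth $\widetilde w$ and $u=F(\widetilde w)\one_{[s_1,S]}$ this is the chain rule. If smooth functions $\widetilde w_n$ tend to $\widetilde w$ in $H^{3/4}$, they converge uniformly, $\widetilde w_n'\to\widetilde w'$ in $H^{-1/4}$, and $F(\widetilde w_n)\one_{[s_1,S]}\rightharpoonup u$ in $H^{1/4}$. So \eqref{chain} holds in general.

We insert $\widehat{\widetilde w}=\widehat{\widetilde g}+\widehat K\widehat u$ in \eqref{chain}. Since $\Re(i\xi\widehat K)=d$, the Cauchy--Schwarz inequality gives
$$
D(u)\le|w(S)|^p+\|\widetilde g\|_*D(u)^{1/2},\qquad\text{hence}\qquad D(u)\le c\,(1+|w(S)|^p).
$$
By \eqref{d}, $\min(\xi^2,1)|\widehat K|^2\le c\,d$. Therefore
$$
\int_1^{S-1}\omega\,ds\le c\int\min(\xi^2,1)\,|\widehat{\widetilde w}|^2d\xi\le c\big(\|\widetilde g\|_*^2+D(u)\big)\le c\,(1+|w(S)|^p).
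$$
By Lemma \ref{wlem}(a), $|w(S)|\le c$ along a sequence $S\to\infty$.
\end{proof}

We now show that a solution cannot come close to a collapse and then expand again. The reason is that the incoming and outgoing regimes would carry the two different exponents $z$ and $\bar z$.

\begin{proof}[Proof of Theorem \ref{t1}]
By \eqref{scal} and \eqref{energy}, it is enough to prove that $|q(0)|\le c$ whenever $(-2,2)\subset I$ and $E\le1$. Suppose that $\psi_n$ are such solutions and $|q_n(0)|\to\infty$. Both $\psi_n$ and its time reversal belong to $\cS$. Let $w_n^-,\omega_n^-$ and $w_n^+,\omega_n^+$ be the corresponding functions.

By Lemma \ref{wlem}(c), $|w_n^\pm|>a_0$ on $[s_0,S_n]$, for some $S_n\to\infty$. Divide $[S_n/2,S_n]$ into $\lfloor\sqrt{S_n}\rfloor$ equal intervals. By Proposition \ref{diss}, on one of them the integral of $\omega_n^-+\omega_n^+$ is at most $c/\sqrt{S_n}$. Let $s_n$ be its midpoint.

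On every unit interval, the $L^2$-distance of $w_n^\pm(s_n+\cdot)$ from its mean tends to zero, and the means are bounded by Lemma \ref{wlem}(a). Along a subsequence, $w_n^\pm(s_n+\cdot)$ therefore converge in $L^2_{\rm loc}(\R)$ to constants of modulus at least $a_0$. The convergence is locally uniform. Indeed, given $\ve>0$, for large $n$ each point of a compact set lies within $\ve$ of a point where the function is $\ve$-close to its limit, and Lemma \ref{wlem}(b) applies at the latter point.

Rescale $\psi_n$ by \eqref{scal} with $\lambda_n=e^{-s_n}$, and let $\widetilde q_n(t)=\lambda_n^\sigma q_n(\lambda_nt)$. The rescaled energies are at most $\lambda_n^\nu\to0$. Along a further subsequence, locally uniformly on $\R\setminus\{0\}$,
$$
\widetilde q_n(t)\to q_\infty(t)=\begin{cases}b_-|t|^{-z},&t<0,\\ b_+t^{-\bar z},&t>0,\end{cases}\qquad b_\pm\ne0 .
$$
By Lemma \ref{vir}, $F(\widetilde q_n)$ is bounded in $L^{p/(p-1)}(-1,1)$. Hence $F(\widetilde q_n)\to F(q_\infty)$ in $L^1_{\rm loc}(\R)$. For $t,L>0$ and large $n$, \eqref{duh}, \eqref{free} and \eqref{energy} give
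$$
\Big|\widetilde q_n(t)-\frac{e^{i\pi/4}}{\sqrt\pi}\int_{-L}^t\frac{F(\widetilde q_n(t'))}{\sqrt{t-t'}}\,dt'\Big|
\le|\widetilde q_n(-L)|+c\,(t+L)^{1/4}\big(\lambda_n^\nu+|\widetilde q_n(-L)|^p\big)^{1/2}.
$$
Let $n\to\infty$, and then $L\to\infty$. The right side tends to zero, because $\frac\nu2=\frac14+\sigma$. Computing the integrals over $(0,t)$ and $(-\infty,0)$, we find
$$
b_+t^{-\bar z}=e^{i\pi/4}\Big(F(b_+)\frac{\Gamma(\frac12-\bar z)}{\Gamma(1-\bar z)}\,t^{-\bar z}+F(b_-)\frac{\Gamma(z)\Gamma(\frac12-z)}{\pi}\,t^{-z}\Big),\qquad t>0 .
$$
Since $\kappa\neq0$, the functions $t^{-z}$ and $t^{-\bar z}$ are linearly independent. Thus $b_-=0$, a contradiction.
\end{proof}

\section{Collapse: convergence to the self-similar solution and proof of Theorem \ref{t2}}\label{s3}

Let $\cS_0$ be the class of $\psi\in\cS$ with $T_+=0$. For these solutions we use \eqref{weq} with $s_1=0$. By Theorem \ref{t1}, Lemma \ref{wlem} and \eqref{free}, for $s,s'\ge0$,
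\begin{equation}\label{bounds}
|w(s)|\le c,\qquad|w(s)-w(s')|\le c|s-s'|^{1/4},\qquad|g(s)|\le ce^{-\sigma s},\qquad |w|>a_0\ \text{ on }[s_0,\infty).
\end{equation}

\begin{lem}\label{unif}
As $s\to\infty$, we have $|w(s)|\to A$ and $\sup_{0\le h\le1}|w(s+h)-w(s)|\to0$, uniformly for $\psi\in\cS_0$.
\end{lem}

\begin{proof}
Take any $\psi_n\in\cS_0$ and $s_n\to\infty$. By \eqref{bounds}, a subsequence of $w_n(s_n+\cdot)$ converges locally uniformly to a bounded function $v\in C^{1/4}(\R)$ with $|v|\ge a_0$. By \eqref{weq} and Proposition \ref{diss},
$$
v=K*f,\quad f:=F(v),\qquad\int_\R\int_0^1|v(s+h)-v(s)|^2\,dh\,ds<\infty .
$$
It is enough to show that $v$ is a constant of modulus $A$. By uniform continuity, $v(s+h)-v(s)\to0$ as $s\to\pm\infty$, for each $h$. The equation then gives $v-A^{-2\mu}F(v)\to0$. Hence $|v|\to A$ at both ends.

Since $\int|K(h+\delta)-K(h)|\,|h|^{1/4}dh\le c\,\delta^{3/4}$ for $0<\delta\le1$, the functions $v$ and $f$ belong to $C^{3/4}$. For bounded $u\in C^{3/4}$, the function $K*u$ is $C^1$, and
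$$
(K*u)'(s)=\int_0^\infty K'(h)\big(u(s-h)-u(s)\big)\,dh .
$$
Let $\chi\in C_c^\infty(\R)$ be real and equal to $1$ on $[-1,1]$. Put $\chi_L=\chi(\cdot/L)$ and $u_L=\chi_Lf$. Taylor's formula for $\chi_L$ gives
$$
(K*u_L)'(s)=\chi_L(s)v'(s)-\chi_L'(s)\int_0^\infty hK'(h)f(s-h)\,dh+O(L^{-2}).
$$
Therefore
$$
D(u_L)=\Re\int\bar u_L\,(K*u_L)'\,ds=-\int(\chi_L^2)'\,\Xi\,ds+O(L^{-1}),
$$
where
$$
\Xi(s)=\frac{|v(s)|^p}{p}+\frac12\Re\Big(\overline{f(s)}\int_0^\infty hK'(h)f(s-h)\,dh\Big).
$$
The function $\Xi$ has the same limit at $+\infty$ and at $-\infty$, so $D(u_L)\to0$. For every test function $\varphi$ we have $|\int\bar u_L\varphi'|\le D(u_L)^{1/2}\|\varphi\|_*$. Thus $f$ is constant, and so is $v$.
\end{proof}

Lemma \ref{unif} still allows a slow drift of the phase. The sign of $d$ excludes this as well, because it makes the circle of equilibria nondegenerate.

\begin{prop}\label{expo}
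There is $\eta_0\in(0,\sigma)$, depending only on $\mu$, such that for every $\psi\in\cS_0$ there is $\theta\in\R$ with $|w(s)-Ae^{i\theta}|\le ce^{-\eta_0s}$ for all $s\ge0$.
\end{prop}

\begin{proof}
Let $W(s)=w(\max(s,s_0))$ for $s\in\R$. By \eqref{weq} and \eqref{bounds},
$$
|W-K*F(W)|\le c\min(1,e^{-\sigma s}).
$$
Write $W=Ae^{Y}$ with $Y=Z_1+i\vartheta$ continuous. Then $|Z_1|\le c$ and $|Y(s)-Y(s')|\le c(1+|s-s'|)$. Put
$$
Z_2(s)=\int_0^\infty e^{-h}\big(\vartheta(s)-\vartheta(s-h)\big)\,dh,\qquad\text{so that}\qquad(\vartheta-Z_2)'=Z_2 .
$$
The vector $Z=(Z_1,Z_2)$ is bounded by $c$. By Lemma \ref{unif} it tends to zero as $s\to\infty$, uniformly in $\psi$. Moreover
\begin{equation}\label{incr}
\vartheta(s)-\vartheta(s-h)=Z_2(s)-Z_2(s-h)+\int_{s-h}^sZ_2 .
\end{equation}

Let $K_0=A^{2\mu}K$, which has integral $1$, and $K_1(s)=\one_{s>0}\int_s^\infty K_0$. We have
$$
\frac{F(W(s-h))}{W(s)}=A^{2\mu}e^{X},\qquad X=2\mu Z_1(s-h)+Y(s-h)-Y(s).
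$$
Here $\Re X$ is bounded, so $|e^X-1-X|\le c|X|^2$. We divide the equation for $W$ by $W(s)$ and use \eqref{incr}. The result is
\begin{equation}\label{lin}
Z_1-(2\mu+1)K_0*Z_1+i\,(Z_2-K_0*Z_2+K_1*Z_2)=\mathcal N,
\end{equation}
\begin{equation}\label{N}
|\mathcal N(s)|\le c\int_0^\infty|K(h)|(1+h)^2\sup_{[s-h,s]}|Z|^2\,dh+c\min(1,e^{-\sigma s}).
\end{equation}

Equation \eqref{lin} and its complex conjugate form a convolution system for $Z$. Put $b=\widehat{K_0}(\xi)$ and $b^*=\overline{\widehat{K_0}(-\xi)}$. Since $\widehat{K_1}=(1-b)/(i\xi)$, the determinant of the symbol is
\begin{align*}
\Delta(\xi)&=-\frac{1+i\xi}{\xi}\Big[\big(1-(2\mu+1)b\big)(1-b^*)+\big(1-(2\mu+1)b^*\big)(1-b)\Big]\\
&=-\frac{1+i\xi}{\xi}\,(1-b)(1-b^*)\Big[4\mu+2-\frac{2\mu}{1-b}-\frac{2\mu}{1-b^*}\Big].
\end{align*}
For real $\xi\neq0$, \eqref{d} shows that $\Im b$ and $\Im b^*$ both have the sign of $-\xi$. So the last bracket is not real, and $\Delta(\xi)\ne0$. Also $\Delta(0)=-4i\mu\Im\widehat{K_0}{}'(0)\neq0$, because $d\simeq\xi^2$ near $0$. Finally $\Delta\to-2i$ at infinity.

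The kernels decay like $e^{-\sigma s}$. Hence $\Delta$ extends analytically and is bounded away from zero on a strip $|\Im\xi|\le\eta_0$, for some $\eta_0\in(0,\sigma/2)$. By the Wiener--Gelfand theorem \cite{GRS}, an element of the convolution algebra $\mathbb C\delta_0+L^1(\R,e^{\eta_0|s|}ds)$ whose transform is bounded away from zero on this strip is invertible. By Cramer's rule, our system has an inverse with entries in that algebra.

For $n\ge1$ let $\|Z\|_{(n)}=\sup_s e_n(s)|Z(s)|<\infty$, where $e_n(s)=\min(e^{\eta_0s},n)$. Since $e_n(s)\le e^{\eta_0|h|}e_n(s-h)$, we obtain $\|Z\|_{(n)}\le c_2\|\mathcal N\|_{(n)}$, with $c_2$ independent of $n$. By \eqref{N},
$$
e_n(s)|\mathcal N(s)|\le c+c\,\|Z\|_{(n)}\int_0^\infty|K(h)|(1+h)^2e^{\eta_0h}\sup_{[s-h,s]}|Z|\,dh .
$$
The integral tends to zero as $s\to\infty$, uniformly in $\psi$. So there is $s_2=s_2(\mu)$ such that the right side is at most $c+\|Z\|_{(n)}/(2c_2)$ for $s\ge s_2$. For $s\le s_2$ the left side is at most $c$. Hence $\|Z\|_{(n)}\le c$ for all $n$, that is, $|Z(s)|\le ce^{-\eta_0s}$. By \eqref{incr}, $\vartheta$ converges to a limit $\theta$ at the same rate.
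\end{proof}

We need two more properties of the profile. The representation $\Gamma(z)\mathsf U(z,\frac12,\zeta)=\int_0^\infty e^{-\zeta v}v^{z-1}(1+v)^{-z-1/2}dv$, valid for $\Re\zeta\ge0$, and \eqref{zA} give
\begin{equation}\label{Psiint}
\Psi(-\tau,x)=\frac{e^{i\pi/4}}{\sqrt\pi}\int_0^\infty\frac{e^{ix^2/4r}}{\sqrt r}\,\frac{A^{2\mu+1}}{(\tau+r)^{z+1/2}}\,dr .
\end{equation}
Next, Kummer's equation and the expansions of $\mathsf U$ at $0$ and $\infty$ give, on $y>0$,
$$
Q''+i\big(zQ+\tfrac y2Q'\big)=0,\qquad Q'(0+)=-A^{2\mu+1},\qquad Q'(y)=O(y^{-1-2\sigma}).
$$
Multiply the equation by the conjugate of $zQ+\frac y2Q'$, take the real part and integrate. This yields $\sigma A^p=(\sigma+\frac14)\int_0^\infty|Q'|^2$, that is,
\begin{equation}\label{EQ}
\|Q'\|^2=\frac{2A^p}{\mu+1}.
\end{equation}
In other words, $\Psi$ has zero energy.

\begin{proof}[Proof of Theorem \ref{t2}]
By translation and scaling we take $T=0$ and $\Lambda=2$, so that $\psi\in\cS_0$. Scaling only multiplies $\Psi$ by a constant phase, and \eqref{main} at $x=0$ shows that the resulting $e^{i\theta}$ does not depend on $\Lambda$.

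Let $\theta$ be given by Proposition \ref{expo}. Put $\eta=(1-4\sigma)\eta_0$ and $\gamma=\sigma-\eta\in(0,\sigma)$. For $0<\rho\le1$ set
$$
\Phi(\rho)=\rho^{-z-1/2}\big(F(w(-\log\rho))-F(Ae^{i\theta})\big).
$$
Interpolating between Proposition \ref{expo} and the H\"older bound in \eqref{bounds}, we have
\begin{equation}\label{Phi}
|\Phi(\rho)|\le c\rho^{-\gamma-1/2},\qquad
|\Phi(\rho)-\Phi(\rho')|\le c\rho^{-\gamma-1/2}\Big|\log\frac\rho{\rho'}\Big|^{\sigma}\quad\text{if }\Big|\log\frac\rho{\rho'}\Big|\le\pi .
\end{equation}
Let $\tau\le\frac12$. We subtract $e^{i\theta}$ times \eqref{Psiint} from \eqref{duh} with $t_1=-1$. The part $r>1-\tau$ of \eqref{Psiint} is bounded by $c$. Using \eqref{free}, we get
$$
|\psi(-\tau,x)-e^{i\theta}\Psi(-\tau,x)|\le|\psi(-1,x)|+c+|J|,\qquad J=\int_0^{1-\tau}\frac{e^{ix^2/4r}}{\sqrt r}\,\Phi(\tau+r)\,dr .
$$
The first bound in \eqref{Phi} gives $|J|\le c\tau^{-\gamma}$. For $x\ne0$ let $r_0=\min(x^2/4,\frac12)$. The part $r\ge r_0$ of $J$ is at most $cr_0^{-\gamma}$. In the remaining part we substitute $v=x^2/4r$, and obtain
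$$
\int_{v_0}^\infty e^{iv}a(v)\,dv=\frac12\int_{v_0}^{v_0+\pi}e^{iv}a(v)\,dv+\frac12\int_{v_0}^\infty e^{iv}\big(a(v)-a(v+\pi)\big)\,dv ,
$$
where $v_0\ge1$ and $a(v)=v^{-1}r^{1/2}\Phi(\tau+r)$. When $v$ increases by $\pi$, the logarithms of $v$, $r$ and $\tau+r$ change by at most $\pi/v$. So \eqref{Phi} gives
$$
|a(v)|\le c|x|^{-2\gamma}v^{\gamma-1},\qquad|a(v)-a(v+\pi)|\le c|x|^{-2\gamma}v^{-1-\eta}.
$$
Thus $|J|\le cr_0^{-\gamma}$. Altogether, for all $x\in\R$ and $0<\tau\le\frac12$,
\begin{equation}\label{allx}
|\psi(-\tau,x)-e^{i\theta}\Psi(-\tau,x)|\le|\psi(-1,x)|+c\big(\tau+\min(x^2,1)\big)^{\eta-\sigma}.
\end{equation}
By Theorem \ref{t1}, $|\psi(-1,x)|\le c(1+|x|^{1/2})$. This proves \eqref{main}.

(i) By \eqref{main}, $v_\tau(y)=e^{-i\theta}\tau^z\psi(-\tau,\sqrt\tau\,y)$ tends to $Q$ locally uniformly. By \eqref{energy} and \eqref{EQ},
$$
\|v_\tau'\|^2=\tau^\nu\|\psi'(-\tau)\|^2=\tau^\nu E+\frac2{\mu+1}|v_\tau(0)|^p\to\|Q'\|^2 .
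$$
So $v_\tau'\to Q'$ weakly in $L^2$ with convergence of the norms, hence strongly.

(ii) By \eqref{duh} and the Hardy--Littlewood--Sobolev inequality,
$$
\|U(-t_2)\psi(t_2)-U(-t_1)\psi(t_1)\|^2\le c\int_{t_1}^{t_2}\!\!\int_{t_1}^{t_2}\frac{|F(q(t))||F(q(t'))|}{|t-t'|^{1/2}}\,dt\,dt'\le c\|F(q)\|^2_{L^{4/3}(t_1,t_2)} .
$$
Since $|F(q(t))|\le c|t|^{-\sigma-1/2}$ and $\sigma<\frac14$, we have $F(q)\in L^{4/3}(-1,0)$. So $\psi(t)$ converges in $L^2$. The form of the limit follows from \eqref{main} and \eqref{tail}.

(iii) By \eqref{allx}, $\psi$ stays bounded on $|x|\ge1$. By conservation of mass, this region contributes $O(1)$. On $|x|\le1$ we have $\big||\psi|^{2\mu}-|\Psi|^{2\mu}\big|\le c(\tau+x^2)^{\eta-1/2}$, and the integral of this is bounded. Finally, by \eqref{tail},
$$
\int_{|x|\le1}|\Psi(-\tau,x)|^{2\mu}dx=\int_{|y|\le\tau^{-1/2}}|Q|^{2\mu}dy=|B|^{2\mu}|\log\tau|+O(1).
$$

It remains to prove the last assertion, for which we drop the normalization. Let $\psi_n(0)\to\psi(0)$ in $H^1$, and let $T_n$ be the forward existence times. For each $t\in(0,T)$ we have $T_n>t$ for large $n$, and $q_n(t)\to q(t)$. Suppose $T_n\ge T+\delta$ along a subsequence, with $\delta>0$. Theorem \ref{t1} for $\psi_n$ would then give $|q(t)|^p\le c(E_++\delta^{-\nu}+t^{-\nu})$ on $(0,T)$, which contradicts blow-up. Hence $T_n\to T$. Now \eqref{main} holds for $\psi$ and for $\psi_n$, $n$ large, with a common $\Lambda$. At $x=0$ it gives $\limsup_n|e^{i\theta_n}-e^{i\theta}|\le c(\tau/\Lambda)^\eta$ for all small $\tau$. So $e^{i\theta_n}\to e^{i\theta}$.
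\end{proof}

\section{Several centres and the critical power: proof of Theorems \ref{t3} and \ref{t4}}\label{s4}

The constants in Theorems \ref{t1} and \ref{t2} do not involve the mass. This lets us classify solutions of infinite mass. A \emph{generalized solution} on $(-\infty,b)$, $b\le\infty$, is a continuous function $v(t,x)$ which solves \eqref{nls} in the sense of distributions, with $\|v'(t)\|$ locally bounded in $t$.

\begin{prop}\label{liou}
Let $v$ be a generalized solution on $(-\infty,b)$ with $\alpha=-2$. Assume that its energy \eqref{energy} is nonpositive at some time $t_1$. Then either $v=0$, or $v(t)=e^{i\theta}\Psi(t-T_0)$ for some $\theta\in\R$ and some finite $T_0\ge b$. In particular, the energy is zero.
\end{prop}

\begin{proof}
The function $v$ is a continuous curve of tempered distributions, and the linear Schr\"odinger equation has unique solutions in this class. So $v$ satisfies \eqref{duh}. On a half-line, the compactly supported functions with a prescribed integral are dense in $L^2$. Hence there are $\phi_n\in H^1$ with $\phi_n(0)=v(t_1,0)$ and $\phi_n'\to v'(t_1)$ in $L^2$. Let $\psi_n$ be the solution with $\psi_n(t_1)=\phi_n$, with energy $E_n$ and interval $(T_-^n,T_+^n)$. Then $\limsup E_n\le0$.

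By \eqref{free}, $U(t)(\phi_n-v(t_1))\to0$ locally uniformly in $(t,x)$. We apply Gronwall's inequality for Abel kernels to \eqref{duh} at $x=0$, in both time directions, and recall that $\psi_n$ continues as long as $\psi_n(t,0)$ is bounded. It follows that $T^n_-\to-\infty$, $\liminf T^n_+\ge b$, and $\psi_n(\cdot,0)\to v(\cdot,0)$ locally uniformly. By \eqref{duh}, $\psi_n\to v$ locally uniformly.

Along a subsequence $T_+^n\to T_0\in[b,\infty]$. If $T_0=\infty$, Theorem \ref{t1} gives $v=0$. Otherwise \eqref{main} applies to $\psi_n$ with $\Lambda_n\to\infty$, and gives $v=e^{i\theta}\Psi(\cdot-T_0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
We first identify the limits of rescalings. Given $t_n$ and $\lambda_n\to0$, put
$$
v_{n,k}(t,x)=a_k^{-1}\lambda_n^\sigma\,\psi(t_n+\lambda_nt,\,y_k+\sqrt{\lambda_n}\,x).
$$
Suppose that on each compact subset of $(-\infty,b)$ all the functions $v_{n,k}(\cdot,0)$ are defined and uniformly bounded for large $n$. Conservation of energy then bounds $\|v_{n,k}'(t)\|$, and the equation bounds $\partial_tv_{n,k}$ in $H^{-1}_{\rm loc}$. So along a subsequence $v_{n,k}\to v_k$ locally uniformly. The rescaled centres move apart. Hence $v_k$ is a generalized solution with $\alpha=2\operatorname{sign}\alpha_k$, and by weak lower semicontinuity
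$$
\sum_ka_k^2\Big(\|v_k'(t)\|^2+\frac{2\operatorname{sign}\alpha_k}{\mu+1}|v_k(t,0)|^p\Big)\le\lim_n\lambda_n^\nu E=0,\qquad t<b .
$$
By Proposition \ref{liou} no term of the sum is negative, so all of them vanish. We conclude that for each $k$
\begin{equation}\label{alt}
v_k=0,\qquad\text{or}\qquad\alpha_k<0\ \text{ and }\ v_k=e^{i\theta}\Psi(\cdot-T_0)\ \text{ with }b\le T_0<\infty .
\end{equation}

Let $m(t)=\max_k|\psi(t,y_k)|^{4\mu}$ and $r(t)=\frac12\min(1,t,T-t)$. We claim that $rm$ is bounded, and use a doubling argument as in \cite{PQS}. Suppose that $r(\bar t_n)m(\bar t_n)\to\infty$. Let $t_n$ maximize $(r(\bar t_n)-|t-\bar t_n|)\,m(t)$ on $|t-\bar t_n|\le r(\bar t_n)$. Put $\delta_n=\frac12(r(\bar t_n)-|t_n-\bar t_n|)$ and $\lambda_n=1/m(t_n)$. Then $m\le2m(t_n)$ on $|t-t_n|\le\delta_n$, and $\delta_n/\lambda_n\to\infty$. So \eqref{alt} holds with $b=\infty$, and all $v_k$ vanish. This contradicts $\max_ka_k|v_k(0,0)|=1$. The claim follows, and it settles the case $T=\infty$.

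Let $T<\infty$. By the claim, \eqref{alt} applies with $t_n=T$, $b=0$ and any $\lambda_n=e^{-s_n}\to0$. Put $\rho_k(s)=a_k^{-1}e^{-\sigma s}|\psi(T-e^{-s},y_k)|$. Every sequence of translates $\rho_k(s_n+\cdot)$ then has a subsequence converging locally uniformly to
\begin{equation}\label{lims}
0\qquad\text{or}\qquad A(1+T_0e^s)^{-\sigma},\quad T_0\ge0 .
\end{equation}
We show that $\rho_k\to A$ or $\rho_k\to0$. If $\rho_k\not\to A$, one of these limits tends to zero at $+\infty$. So $\rho_k(s_n')\to0$ for some $s_n'\to\infty$. Suppose that $\limsup\rho_k>a$ for some $a\in(0,A)$, and let $s_n$ be the first time after $s_n'$ at which $\rho_k=a$. By \eqref{lims}, $\rho_k(s_n'+\cdot)\to0$ locally uniformly, so $s_n-s_n'\to\infty$. A limit of $\rho_k(s_n+\cdot)$ therefore equals $a$ at $s=0$ and is at most $a$ for $s<0$. No function in \eqref{lims} has this property. Hence $\rho_k\to0$.

Let $\Sigma=\{k:\rho_k\to A\}$. In \eqref{alt} we must have $T_0=0$ for $k\in\Sigma$, and $v_k=0$ for $k\notin\Sigma$. Evaluating at $t=-1$ gives the convergence of the profiles, with $\theta_k(t)=\arg\psi(t,y_k)$ for $k\in\Sigma$. The limit of $\tau^\nu\|\psi'\|^2$ follows from conservation of energy. Finally, the proof of Lemma \ref{hold} applies to the vector $(\psi(t,y_k))_k$, since it uses only the modulus of the kernel of $U$. It shows that $(T-t)m(t)$ is bounded away from zero near $T$. Hence $\Sigma\ne\emptyset$.
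\end{proof}

\begin{proof}[Proof of Theorem \ref{t4}]
We normalize so that $\psi\in\cS_0$, and define $w$ and $K$ with $z=\sigma=\frac14$. Equation \eqref{weq}, Lemma \ref{hold} and Lemma \ref{wlem}(c) remain valid. So $|w|>a_0$ for large $s$, and $g=O(e^{-s/4})$. By \eqref{quarter} and \eqref{stir},
$$
\Re\widehat K(\xi)=e^{2\pi\xi}\Im\widehat K(\xi)>0,\qquad|\widehat K(\xi)|\sim\xi^{-1/2}\quad(\xi\to+\infty).
$$
We have $\tau\|\psi'\|^2=\tau E+|w|^4$. If the theorem fails, there are $0<\gamma<\gamma'<\frac1{2\pi}$ such that $|w(s)|^4\le\gamma\log s$ for large $s$. Put $u=F(w)\one_{[0,S]}$ and $P=\int_0^S|w|^4$. Pairing \eqref{weq}, for $s_1=0$, with $u$ gives
$$
P=\frac1{2\pi}\int\widehat K\,|\widehat u|^2d\xi+O(1)\qquad(S\to\infty).
$$
The imaginary part shows that $\int\Im\widehat K\,|\widehat u|^2=O(1)$. In the real part we split the integral at $\xi=\gamma'\log S$. Since $\|u\|^2\le(\gamma\log S)^{1/2}P$ for large $S$, we find
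$$
P\le O(S^{2\pi\gamma'})+(1+o(1))(\gamma/\gamma')^{1/2}P .
$$
Hence $P=o(S)$, which contradicts $|w|>a_0$.
\end{proof}

We end with some comments and open questions.

\begin{remark}
The results also cover the three-dimensional model of \cite{ADFT1,ADFT2}. There $\psi=\phi+q/(4\pi|x|)$, with the boundary condition $\phi(0)=\gamma|q|^{2\mu}q$. The component of $\psi$ orthogonal to the radial functions evolves freely. The radial component, multiplied by $4\pi|x|$ and extended evenly to the line, solves \eqref{nls} with $\alpha=8\pi\gamma$ and equals $q$ at the origin. Thus, for $\gamma<0$ and $\mu>1$, every finite-energy blow-up solution in $\R^3$ satisfies $(T-t)^zq(t)\to(4\pi|\gamma|)^{-1/(2\mu)}Ae^{i\theta}$ for some $\theta$.
\end{remark}

\begin{remark}
Theorem \ref{t2} identifies the singularity which appears in the range $1<\mu<2$ discussed in \cite{CFNT}. It absorbs no mass. The collapsing core reaches the width $\ve$ of the regularization when $T-t\simeq\ve^2$. At that time its amplitude is of order $\ve^{-1/(2\mu)}$ and its mass is of order $\ve^{1-1/\mu}$, whatever the initial datum. We do not address the limit of the regularized dynamics after time $T$.
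\end{remark}

\begin{remark}
For $N\ge2$ we have not proved a rate of convergence, nor the existence of asymptotic phases. Centres with different powers are not treated. For $\mu=1$, Theorem \ref{t4} is only a lower bound along a sequence of times. A full classification at that power would have to include the pseudoconformal solutions of \cite{HL1}, and it remains open.
\end{remark}

\end{document}
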